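\documentclass{amsart}
\usepackage[a4paper,centering,textwidth=145mm,textheight=215mm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
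\newtheorem{remark}[proposition]{Remark}

\title[Primary decomposition of torsors]{Power operations and\\ primary decomposition of torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Power operations $\psi^N$, $N\in\ZZ$, are defined on the Galois cohomology set $H^1(F,G)$ of every quasi-split reductive group over an arbitrary field. They attach to each torsor primary components defined over the base field. This extends to all reductive groups both Brauer's primary decomposition of central simple algebras and the reduced model of an Albert algebra. For hermitian forms of unitary type the $2$-primary component is computed explicitly, and it yields an isomorphism of Witt groups.
\end{abstract}

\maketitle

\section*{Introduction}

Central simple algebras can be studied one prime at a time: by a theorem of Brauer, each of them is a tensor product of algebras of prime power degree. This convenience disappears when the algebra carries additional structure, and the customary substitute is scalar extension. The exact sequences of Witt groups found by Lewis~\cite{L} and by Parimala--Sridharan--Suresh~\cite[App.~2]{BP} are a case in point. They grew into the octagons of Grenier-Boley--Mahmoudi~\cite{GBM} and First~\cite{First}, and Lewis--Tignol~\cite{LT} have now traced them to a categorical source. But they require a quadratic subfield, and in the proof of Serre's Conjecture~II for classical groups~\cite{BP} they are put to work only after an extension of odd degree has discarded every prime other than~$2$. Likewise, the behaviour of a semisimple group at a prime~$p$, for instance its Tits $p$-index~\cite{DCG}, is read off over extensions of degree prime to~$p$.

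The way back to the base field is the hard part. Bayer-Fluckiger--Lenstra~\cite{BL} proved that isometry of hermitian forms can be tested after an extension of odd degree, but objects constructed over such an extension are seldom known to descend. It is open whether the anisotropic part of an orthogonal involution does (see~\cite{BQ}), although Nokhodkar~\cite{Nok} recently settled the case of Galois extensions. Apart from Brauer's theorem, the best-known instance in which a prime can be isolated over the base field itself is due to Serre and Rost: every Albert algebra has a \emph{reduced model}, which retains its invariants modulo~$2$ and forgets its invariant modulo~$3$; see~\cite[\S9]{Serre} and~\cite{PR}. That construction rests on the classification of reduced Albert algebras by quadratic forms.
\medbreak

We show here that these two examples are instances of a general fact, which needs no classification. Let $G$ be a quasi-split reductive group over an arbitrary field~$F$. After fixing a pinning, which is immaterial if $G$ is adjoint, we construct maps
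\[
 \psi^N\colon H^1(F,G)\longrightarrow H^1(F,G)\qquad(N\in\ZZ)
\]
that commute with scalar extension, depend periodically on $N$, and satisfy $\psi^M\psi^N=\psi^{MN}$; see Theorems~\ref{thm:indep} and~\ref{thm:props}. They preserve maximal tori and isotropy, and they multiply the Tits class by~$N$. In characteristic~$0$ they multiply the Rost invariant by $N^2$ (Theorem~\ref{thm:rost}).

The idempotent operations give our main result, Theorem~\ref{thm:primary}. \emph{Every $G$-torsor $E$ has, for each prime $p$, a component $E_p$ defined over $F$ and natural in~$F$. It becomes isomorphic to $E$ over an extension of degree prime to $p$, and for each prime $\ell\neq p$ it becomes trivial over an extension of degree prime to~$\ell$.} Since every reductive group is an inner form of a quasi-split one, every reductive group thus has primary components. In particular, trialitarian algebras and groups of type $E_8$ have reduced models. We also obtain, from any group of type $E_8$ in characteristic~$0$ whose Rost invariant is nonzero modulo~$5$, a non-isomorphic group with the same maximal tori over all extensions (Corollary~\ref{cor:E8}). In \S\ref{sec:witt} we return to Witt groups, and show that the odd part of an algebra with unitary involution can be removed over the base field, with control of the dimension of each form (Theorem~\ref{thm:witt}).

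The definition of $\psi^N$ is short. A regular element $x$ in the Lie algebra of a maximal torus $T\subset\Aut(E)$ determines a class $\xi\in H^1(F,T)$, and $\psi^N(E)$ is the twist of $E$ by $(N-1)\xi$. The class $\xi$ has a long history. It is a Lie algebra version of Steinberg's reduction of torsors to tori~\cite{St}; it is closely related to the splitting invariant of Langlands--Shelstad (see~\cite{Kot}); and for adjoint groups it is represented by the open orbit in a toric Hessenberg variety~\cite{DPS}. What has to be proved is that the twist is independent of $T$ and $x$. For this we use Kostant's section and the commutativity of regular centralisers, as they appear in the study of the Hitchin fibration by Donagi--Gaitsgory~\cite{DG} and Ng\^o~\cite{Ngo}, together with the theorem of Raghunathan--Ramanathan~\cite{RR} on torsors over the affine line. The notation $\psi^N$ is borrowed from the unstable Adams operations on classifying spaces in topology~\cite{AM}.

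The closest earlier work known to us is that of Borovoi--Reichstein~\cite{BR}. They define a power operation on $H^1(F,G)$ for local and global fields and show, using an appendix by Gille, that over arbitrary fields no such operation can be functorial in~$G$. There is no conflict with our results, since $\psi^N$ is not claimed to commute with arbitrary homomorphisms.

Some natural goals are not reached. We do not prove that a torsor is determined by its primary components, nor that the Tits index of a $p$-primary component is its Tits $p$-index. Accordingly, this paper settles neither the question on orthogonal involutions recalled above nor the remaining cases of Conjecture~II.

\subsection*{Notation}

Reductive groups are connected, and groups act on their torsors on the right. Cohomology is flat cohomology, which agrees with \'etale cohomology for smooth groups. For commutative groups $H^1$ is written additively. We use the same letter for a torsor and for its class.

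\section{Marked tori}
\label{sec:marked}

In this section $R$ is a field or a complete discrete valuation ring, and $G$ is a quasi-split reductive group over $R$, with centre~$Z$.

\subsection{Definitions}

Fix opposite Borel subgroups $B$, $B^-$ of $G$, with unipotent radicals $U$, $U^-$, and put $T_0=B\cap B^-$. Let $\Delta$ be the set of simple roots. We write $\fg$ for the Lie algebra of the \emph{adjoint} group $G/Z$, and $\ft_0$, $\fb$, $\fb^-$, $\fu$ for the subalgebras corresponding to $T_0$, $B$, $B^-$, $U$. The action of $g\in G$ on $y\in\fg$ is denoted by $g\cdot y$.

The sum of the simple root spaces is an invertible module over the \'etale $R$-algebra attached to $\Delta$, hence it is free. Fix a generator $e$. After splitting $G$ we have $e=\sum_{\alpha\in\Delta}e_\alpha$, where $e_\alpha$ generates the root space $\fg_\alpha$. The affine subspace
\[
 \cA=e+\fb^-\subset\fg
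\]
is stable under $U^-$: for $u\in U^-$, the element $u\cdot e-e$ involves only weights of height at most~$0$.

Let $E$ be a $G$-torsor over an $R$-scheme $S$. The group $H_E=\Aut(E)$ is an inner form of $G$ acting on $E$ on the left, and $\fg_E=E\times^G\fg$ is the Lie algebra of $H_E/Z$. Each point $z$ of $E$ gives an isomorphism $y\mapsto z\cdot y$ from $\fg$ to $\fg_E$, whose inverse is written $x\mapsto z^{-1}\cdot x$. For $x\in\fg_E(S)$ we set
\begin{equation}\label{eq:Y}
 Y(E,x)=\{z\in E\mid z^{-1}\cdot x\in\cA\}/U^-\ \subset\ E/U^-.
\end{equation}
The centraliser of $x$ in $H_E$ acts on $Y(E,x)$.

A \emph{marked torus} of $E$ is a pair $(T,x)$, where $T$ is a maximal torus of $H_E$ and $x$ is a section of $\Lie(T/Z)$ such that $\alpha(x)$ is invertible for every root $\alpha$. Over an infinite field every maximal torus can be marked. Indeed, each root belongs to a basis of the character group of $T/Z$, so its differential is nonzero in every characteristic.

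\begin{lemma}\label{lem:torsor}
If $(T,x)$ is a marked torus of $E$, then $Y(E,x)$ is a $T$-torsor. This torsor is trivial if $E=G$ and $T=T_0$.
\end{lemma}

\begin{proof}
The first assertion is local for the \'etale topology, so we may assume that $G$ is split, $E=G$ and $T=T_0$.

Let $g$ be a geometric point of $G$ with $g^{-1}\cdot x\in\cA$. By the Bruhat decomposition, $g=bnu$ with $b\in B$, $u\in U^-$ and $n$ representing an element $w$ of the Weyl group. Then $n^{-1}b^{-1}\cdot x$ lies in $\cA\cap(n^{-1}\cdot\fb)$. Every element of $\cA$ has a nonzero component in each simple root space, so $w$ maps all simple roots to positive roots, and $w=1$. The subscheme of $G$ defined by $g^{-1}\cdot x\in\cA$ is therefore contained in the open cell $B\times U^-$. Consequently
\[
 Y(E,x)=\{b\in B\mid b^{-1}\cdot x\in\cA\}.
\]

For $b=tu$ with $t\in T_0$ and $u\in U$, we have $b^{-1}\cdot x=u^{-1}\cdot x\in x+\fu$. The intersection of $x+\fu$ with $\cA$ is the single point $x+e$. The map $U\to x+\fu$, $u\mapsto u^{-1}\cdot x$, is an isomorphism, because on the successive quotients of the filtration by height it is diagonal with the units $\pm\alpha(x)$ as entries. Hence there is a unique $u_0\in U$ with $u_0^{-1}\cdot x=x+e$, and $Y(E,x)=T_0u_0$.

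If $E=G$ and $T=T_0$ over $S$ itself, then $u_0$ is defined over $S$ by uniqueness. This gives the second assertion.
\end{proof}

We write $\xi(E,x)\in H^1(S,T)$ for the class of $Y(E,x)$.

\subsection{Twisting}

Let $I\subset H_E$ be a smooth commutative subgroup and $P$ an $I$-torsor. The contracted product
\[
 P*E=P\times^IE
\]
is the $G$-torsor obtained by gluing copies of $E$ along a cocycle for $P$. Since $I$ is commutative, it is again a subgroup of $H_{P*E}$, and $P*(P'*E)\simeq(P+P')*E$. A section $x$ of $\fg_E$ fixed by $I$ glues to a section of $\fg_{P*E}$, still denoted by $x$. The schemes~\eqref{eq:Y} glue along with it, so
\begin{equation}\label{eq:glue}
 Y(P*E,x)=P\times^IY(E,x).
\end{equation}

\begin{lemma}\label{lem:twist}
Let $(T,x)$ be a marked torus of $E$ and $\eta\in H^1(S,T)$.
\begin{enumerate}
\item[(a)] The pair $(T,x)$ is a marked torus of $\eta*E$, and $\xi(\eta*E,x)=\eta+\xi(E,x)$.
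\item[(b)] If $S$ is affine and $\xi(E,x)=0$, then $E$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from~\eqref{eq:glue}. In (b), the scheme $E/U^-$ has a section, so $E$ is induced from a $U^-$-torsor. That torsor is trivial, since $S$ is affine and $U^-$ is a successive extension of vector groups.
\end{proof}

For $N\in\ZZ$ we define
\begin{equation}\label{eq:def}
 \psi^N(E,x)=\bigl((N-1)\,\xi(E,x)\bigr)*E.
\end{equation}
By Lemma~\ref{lem:twist}(a), this torsor has the marked torus $(T,x)$, with class $N\xi(E,x)$.

\subsection{Regular elements}

In this subsection $R=F$ is a field of characteristic~$0$. We extend~\eqref{eq:def} to elements $x$ that need not be semisimple.

Let $\fg^\reg\subset\fg$ be the open set of elements whose centraliser has minimal dimension, and let $\chi\colon\fg\to\fc=\Spec F[\fg]^G$ be the adjoint quotient. Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,e')$ with $h\in\ft_0$, and put $\Sigma=e+\ker(\ad e')$. We use the following results of Kostant~\cite{K63}, \cite[\S1]{K78}.
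\begin{enumerate}
\item[(K1)] The complement of $\fg^\reg$ has codimension at least~$3$.
\item[(K2)] The map $\chi\colon\fg^\reg\to\fc$ is smooth, and each geometric fibre is a single orbit.
\item[(K3)] We have $\Sigma\subset\fg^\reg$, and $\chi\colon\Sigma\to\fc$ is an isomorphism.
\item[(K4)] The action map $U^-\times\Sigma\to\cA$ is an isomorphism.
\end{enumerate}
The next statement is well known (compare \cite[\S\S2.1--2.2]{Ngo}); we include a proof.

\begin{proposition}\label{prop:regular}
Let $E$ be a $G$-torsor over an $F$-scheme $S$, and let $x\in\fg_E(S)$ be regular at every point. The centraliser $I_x\subset H_E$ of $x$ is smooth and commutative, and $Y(E,x)$ is an $I_x$-torsor. If $(T,x)$ is a marked torus, then $I_x=T$.
\end{proposition}

\begin{proof}
By (K4), the scheme $Y(E,x)$ is identified with $\{z\in E\mid z^{-1}\cdot x\in\Sigma\}$. By (K3), the element $z^{-1}\cdot x$ does not depend on the point $z$ of this scheme. So $I_x$ acts simply transitively on its points whenever there are any.

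\'Etale locally $E$ is trivial, and $x$ is pulled back from the tautological element on $\fg^\reg$. In that universal case, the structure map of $Y(E,x)$ is the action map $G\times\Sigma\to\fg^\reg$. Its source and target are smooth over $\fc$, and by (K2) it is an orbit map on each geometric fibre. It is therefore smooth and surjective. Hence $Y(E,x)$ is an $I_x$-torsor and $I_x$ is smooth.

If $(T,x)$ is a marked torus, then $T\subset I_x$, and $Y(E,x)$ is a torsor under both groups by Lemma~\ref{lem:torsor}. Thus $I_x=T$. In the universal case, this shows that $I_x$ is commutative over the dense open set of regular semisimple elements. As $I_x$ is smooth over $\fg^\reg$, it is commutative everywhere.
\end{proof}

Formula~\eqref{eq:def} thus defines a $G$-torsor $\psi^N(E,x)$ over $S$ for every regular section $x$, with $\xi(E,x)$ taken in $H^1(S,I_x)$. Its formation commutes with change of the base~$S$.

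\section{Power operations}
\label{sec:power}

From now on $F$ is an arbitrary field, unless otherwise stated, and $G$ is a quasi-split reductive $F$-group with $B$, $B^-$ and $e$ chosen as in \S\ref{sec:marked}.

\subsection{Independence of the marked torus}

\begin{lemma}\label{lem:homotopy}
Assume that $F$ has characteristic~$0$. Let $V$ be an open subset of a finite-dimensional $F$-vector space, with complement of codimension at least~$2$. The fibres of a $G$-torsor over $V$ at any two rational points are isomorphic.
\end{lemma}

\begin{proof}
Let $x_0$, $x_1\in V(F)$. The lines through $x_i$ that meet the complement of $V$ are contained in a proper closed subset. Since $F$ is infinite, there is a rational point $x_2$ such that the lines $x_0x_2$ and $x_1x_2$ both lie in~$V$. In characteristic~$0$, every $G$-torsor over the affine line is pulled back from $F$, by the theorem of Raghunathan--Ramanathan~\cite{RR}. So the fibres at $x_0$ and $x_1$ are both isomorphic to the fibre at~$x_2$.
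\end{proof}

\begin{theorem}\label{thm:indep}
Let $E$ be a $G$-torsor over $F$ and $N\in\ZZ$. If $(T,x)$ and $(T',x')$ are marked tori of $E$, then $\psi^N(E,x)\simeq\psi^N(E,x')$.
\end{theorem}

\begin{proof}
Suppose first that $F$ has characteristic~$0$. Let $V$ be the set of regular elements in the vector space $\fg_E$, and let $v$ be the tautological section of $\fg_E$ over $V$. By Proposition~\ref{prop:regular}, $\psi^N(E_V,v)$ is a $G$-torsor over $V$ whose fibres at $x$ and $x'$ are the two torsors in the statement. We conclude by (K1) and Lemma~\ref{lem:homotopy}.

Now let $F$ have positive characteristic. Choose a complete discrete valuation ring $R$ with residue field $F$ and fraction field $K$ of characteristic~$0$. The group $G$ is the twist of a split pinned group by an action of the absolute Galois group of $F$ on its based root datum. This Galois group is the fundamental group of $\Spec R$, so $G$, $B$ and $B^-$ lift to $R$; so does $e$.

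Since $R$ is complete, $E$ lifts to a $G$-torsor $\cE$ over $R$, and the tori $T$, $T'$ lift to maximal tori of $H_\cE$; see \cite[XI.4.1, XXIV.8.1]{SGA3}. Arbitrary lifts $\tilde x$, $\tilde x'$ of $x$, $x'$ to the corresponding Lie algebras are markings. By the first case, the torsors $\psi^N(\cE,\tilde x)$ and $\psi^N(\cE,\tilde x')$ become isomorphic over $K$. Torsors under a reductive group over a complete discrete valuation ring that are isomorphic over the fraction field are isomorphic (Nisnevich; see~\cite{Guo}). Restriction to the closed point completes the proof.
\end{proof}

If $F$ is infinite, we may now define $\psi^N\colon H^1(F,G)\to H^1(F,G)$ by
\[
 \psi^N(E)=\psi^N(E,x)\qquad\text{for any marked torus $(T,x)$ of $E$.}
\]
If $F$ is finite, $H^1(F,G)$ is a single point by Lang's theorem, and $\psi^N$ is the identity. The same definition applies over every extension of~$F$.

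\subsection{Periodicity}

Let $W$ be the Weyl group of $G$ and $F_0$ the minimal splitting field of $T_0$. Put
\[
 n_G=|W|\cdot[F_0:F].
\]
For a maximal torus $T$ of $H_E$, the Galois action on the characters of $T$ is the action on the characters of $T_0$ twisted by a cocycle with values in $W$. Hence $T$ is split by a Galois extension of degree dividing $n_G$, and
\begin{equation}\label{eq:kill}
 n_G\cdot H^1(F,T)=0.
\end{equation}

\begin{theorem}\label{thm:props}
The maps $\psi^N$ have the following properties.
\begin{enumerate}
\item[(a)] They fix the trivial torsor and commute with scalar extension.
\item[(b)] The map $\psi^0$ is trivial, $\psi^1$ is the identity, and $\psi^M\psi^N=\psi^{MN}$. Moreover, $\psi^N$ depends only on $N$ modulo $n_G$.
\item[(c)] Every maximal torus of $H_E$ is isomorphic to a maximal torus of $H_{\psi^N(E)}$. If $H_E$ has a parabolic subgroup of a given type, then so does $H_{\psi^N(E)}$.
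\item[(d)] Let $1\to C\to\widetilde G\to G\to1$ be a central extension with $\widetilde G$ reductive, and let $\partial\colon H^1(F,G)\to H^2(F,C)$ be the connecting map. Then $\partial\psi^N(E)=N\,\partial(E)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Over an infinite field, the trivial torsor has a marked torus of class $0$ by Lemma~\ref{lem:torsor}, so it is fixed by $\psi^N$. This accounts for all the assertions when $F$ is finite. Assume that $F$ is infinite, let $(T,x)$ be a marked torus of $E$, and put $\xi=\xi(E,x)$.

Part (a) holds because~\eqref{eq:def} commutes with scalar extension.

The torsor $\psi^N(E)$ has the marked torus $(T,x)$ with class $N\xi$. For $N=0$ it is thus trivial by Lemma~\ref{lem:twist}(b). In general,
\[
 \psi^M\psi^N(E)=\bigl((M-1)N\xi\bigr)*\bigl((N-1)\xi*E\bigr)=\bigl((MN-1)\xi\bigr)*E.
\]
Together with~\eqref{eq:kill}, this proves (b).

For (c), recall that any maximal torus $T$ can be marked, and that it survives twisting by a $T$-torsor. If $T$ is chosen inside a parabolic subgroup, that subgroup is twisted into a parabolic subgroup of the same type.

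For (d), let $\partial_T\colon H^1(F,T)\to H^2(F,C)$ be the connecting homomorphism attached to the inverse image of $T$ in the twist of $\widetilde G$ by $E$. The usual formula for the effect of twisting on connecting maps reads $\partial(\eta*E)=\partial_T(\eta)+\partial(E)$. Taking $\eta=-\xi$ gives $\partial_T(\xi)=\partial(E)$. Taking $\eta=(N-1)\xi$ then gives (d).
\end{proof}

If $G$ is a torus, then $Y(E,0)=E$ and $\psi^N$ is multiplication by $N$. For $G=\mathrm{PGL}_n$, part (d) shows that $\psi^N(A)$ is the central simple algebra of degree $n$ that is Brauer equivalent to $A^{\otimes N}$.

\begin{remark}\label{rem:adjoint}
Suppose that $G$ is adjoint. The pairs $(B,B^-)$ are conjugate under $G(F)$. The group $T_0(F)$ is the group of units of the \'etale algebra attached to $\Delta$, so it permutes the choices of $e$ transitively. Since inner automorphisms act trivially on $H^1(F,G)$, the maps $\psi^N$ do not depend on these choices, and they commute with all automorphisms of $G$.

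Now let $H$ be any reductive $F$-group. It is the twist of its quasi-split inner form by a torsor $E$ under the adjoint group. Twisting by $\psi^N(E)$ instead gives a well-defined inner form $H^{(N)}$ of $H$.
\end{remark}

\subsection{The Rost invariant}

In this subsection $F$ has characteristic~$0$ and $G$ is absolutely simple and simply connected. Let $r\colon H^1(F,G)\to H^3(F,\mathbb{Q}/\ZZ(2))$ be the Rost invariant~\cite{GMS}.

For a smooth $F$-variety $X$, let $M(X)$ be the \'etale motivic cohomology group $H^4(X,\ZZ(2))$. We need the following facts from~\cite{Kahn} and \cite[\S3]{Mer}.
\begin{enumerate}
\item[(M1)] We have $M(\Spec F)=H^3(F,\mathbb{Q}/\ZZ(2))$, and $\CH^2(X)$ embeds in $M(X)$. The group $M(X)$ is unchanged on passing to a vector bundle over $X$ or removing a closed subset of codimension at least~$3$.
\item[(M2)] Let $\Omega$ be an open subset of a representation of $G$, with complement of codimension at least~$3$, such that $\Omega\to\Omega/G$ is a $G$-torsor. Then $M(\Omega/G)=M(\Spec F)\oplus\ZZ c$. The value of $c$ at any point is the Rost invariant of the fibre of $\Omega$ at that point. Over an algebraic closure, the pull-back of $c$ to $\Omega/T_0$ is a nonzero element $q$ of $\CH^2(\Omega/T_0)=\Sym^2(T_0^*)$, where $T_0^*$ is the character group.
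\end{enumerate}
For a $G$-torsor $\cE$ over $X$, pull $c$ back to $(\cE\times\Omega)/G$. By (M1) this defines a class $c(\cE)\in M(X)$, natural in $X$, whose values at points are the Rost invariants of the fibres of~$\cE$.

\begin{theorem}\label{thm:rost}
For every $G$-torsor $E$ we have $r\bigl(\psi^N(E)\bigr)=N^2\,r(E)$.
\end{theorem}

\begin{proof}
The variety $X=(\Omega\times\fg^\reg)/G$ carries a $G$-torsor $\cE$ and a tautological regular section $v$ of $\fg_\cE$. Put $\cE'=\psi^N(\cE,v)$. By (K1) and (M1) we have $M(X)=M(\Omega/G)$, hence
\[
 c(\cE')=k\,c(\cE)+a\qquad\text{for some $k\in\ZZ$ and $a\in M(\Spec F)$.}
\]
If $(T,x)$ is a marked torus of a torsor $E$ over $F$, then $(E,x)$ is the fibre of $(\cE,v)$ at a rational point of $X$. This is because the twist of $\Omega$ by $E$ is a nonempty open subset of a vector space. Therefore $r(\psi^N(E))=k\,r(E)+a$. The trivial torsor shows that $a=0$.

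To compute $k$, extend scalars to an algebraic closure and choose a regular element $x_0\in\ft_0$. It defines a map $\Omega/T_0\to X$. The pull-back of $\cE$ is induced from the $T_0$-torsor $P=\Omega$ over $\Omega/T_0$. By Lemma~\ref{lem:torsor} and~\eqref{eq:glue}, the pull-back of $Y(\cE,v)$ is $P$. So the pull-back of $\cE'$ is induced from $NP$. Multiplication by $N$ on $T_0$ acts on $\Sym^2(T_0^*)$ as $N^2$. Thus $N^2q=kq$, and $k=N^2$.
\end{proof}

\section{Primary components}
\label{sec:primary}

\subsection{Definitions}

For a prime $p$, choose an integer $N_p$ that is congruent to $1$ modulo the $p$-part of $n_G$ and to $0$ modulo the prime-to-$p$ part of $n_G$. The \emph{$p$-primary component} of a $G$-torsor $E$ is
\[
 E_p=\psi^{N_p}(E).
\]
By Theorem~\ref{thm:props}(b), it does not depend on the choice of $N_p$, and it is trivial if $p$ does not divide~$n_G$.

The \emph{index} $\ind E$ is the greatest common divisor of the degrees of the finite extensions that trivialise $E$. By an \emph{invariant} we mean a natural transformation $a\colon H^1(-,G)\to\mathcal{M}$ on field extensions of $F$ that vanishes on the trivial torsor. Here $\mathcal{M}$ is a functor with values in torsion abelian groups, such that for every prime $\ell$ the restriction maps along finite extensions of degree prime to $\ell$ are injective on $\ell$-primary parts. Normalised cohomological invariants and the Brauer classes of Tits algebras are examples.

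\begin{theorem}\label{thm:primary}
Let $E$ be a torsor under a quasi-split reductive group $G$ over an arbitrary field $F$, and let $p$ be a prime.
\begin{enumerate}
\item[(a)] The formation of $E_p$ commutes with scalar extension. We have $(E_p)_p\simeq E_p$, and $(E_p)_\ell$ is trivial for $\ell\neq p$.
\item[(b)] There is a finite separable extension $F_p/F$ of degree prime to $p$ over which $E\simeq E_p$ and all the torsors $E_\ell$ with $\ell\neq p$ are trivial.
\item[(c)] The index of $E_p$ is the $p$-part of the index of $E$.
\item[(d)] For every invariant $a$, the element $a(E_p)$ is the $p$-primary part of $a(E)$. Thus $a(E)=\sum_pa(E_p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from Theorem~\ref{thm:props}(a),(b), since $n_G$ is replaced by one of its divisors under scalar extension.

For (b), we may assume that $F$ is infinite. Choose a marked torus $(T,x)$, and decompose $\xi=\xi(E,x)$ as the sum of its primary parts $\xi_\ell=N_\ell\,\xi$ in the torsion group $H^1(F,T)$. Then $E_\ell=(\xi_\ell-\xi)*E$, and this torsor has the marked torus $(T,x)$ with class $\xi_\ell$. Let $F_p$ be the fixed field of a Sylow $p$-subgroup in a finite Galois extension splitting $T$. The group $H^1(F_p,T)$ is $p$-primary. Hence, over $F_p$, we have $\xi_p=\xi$ and $\xi_\ell=0$ for $\ell\neq p$. Lemma~\ref{lem:twist}(b) completes the proof of~(b).

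For $\ell\neq p$, the torsor $E_p$ is trivial over $F_\ell$. So $\ind E_p$ is prime to $\ell$, and the $\ell$-primary part of $a(E_p)$ vanishes. On the other hand, $E$ and $E_p$ are isomorphic over $F_p$. Extension to $F_p$ does not change the $p$-part of the index, and it is injective on the $p$-primary part of $\mathcal{M}(F)$. This proves (c) and~(d).
\end{proof}

For $G=\mathrm{PGL}_n$ we recover Brauer's theorem. For an arbitrary reductive group $H$ we set $H_p=H^{(N_p)}$, as in Remark~\ref{rem:adjoint}. Theorems~\ref{thm:props} and~\ref{thm:primary} then give the following.

\begin{corollary}\label{cor:groups}
Every reductive $F$-group $H$ has, for each prime $p$, a canonical inner form $H_p$ with the following properties.
\begin{enumerate}
\item[(a)] It becomes isomorphic to $H$ over an extension of degree prime to $p$. For each prime $\ell\neq p$, it becomes quasi-split over an extension of degree prime to $\ell$.
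\item[(b)] Its Tits class is the $p$-primary part of the Tits class of $H$.
\item[(c)] It contains a copy of every maximal torus of $H$, and it has parabolic subgroups of all the types that occur in $H$.
\end{enumerate}
\end{corollary}

\subsection{Example: Albert algebras and trialitarian algebras}

Let $F$ have characteristic different from $2$ and $3$.

Torsors under the split group of type $F_4$ are Albert algebras, and $n_G=2^7\cdot3^2$. An Albert algebra $J$ has invariants $f_3$, $f_5$ modulo~$2$ and $g_3$ modulo~$3$. It is reduced if and only if $g_3(J)=0$, and reduced Albert algebras are determined by $f_3$ and $f_5$; see~\cite[Ch.~IX]{KMRT}. By Theorem~\ref{thm:primary}(d), the component $J_2$ is therefore the reduced model of $J$. The component $J_3$ has the same invariant $g_3$ as $J$, and its invariants $f_3$ and $f_5$ vanish.

Next, let $L$ be a cubic field extension of $F$ and let $G$ be the corresponding quasi-split adjoint group of type $D_4$. A $G$-torsor gives a trialitarian algebra, whose underlying algebra $A$ is central simple of degree $8$ and exponent dividing $2$ over $L$; see~\cite[\S\S43--44]{KMRT}. There are again two components. The $2$-primary one has the same underlying algebra $A$, and it plays the part of a reduced model. The underlying algebra of the $3$-primary one is split, so this component comes from a twisted composition. Thus, however complicated $A$ may be, all the $3$-primary invariants of a trialitarian algebra are those of a twisted composition defined over $F$. This applies in particular to the invariant of degree~$3$ considered in~\cite{DCG}.

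In the same way, $H_2$ has trivial Tits algebras for every group $H$ of type $E_6$, and $H_3$ has trivial Tits algebras for every group $H$ of type $E_7$.

\subsection{Example: Groups of type \texorpdfstring{$E_8$}{E8}}

For the split group $G$ of type $E_8$, torsors are the same thing as groups of type $E_8$, and $n_G=2^{14}\cdot3^5\cdot5^2\cdot7$.

The $7$-primary component is always trivial. To see this, note that in the standard coordinates a Sylow $7$-subgroup of $W$ permutes seven coordinates cyclically, and that the $E_8$ lattice contains $2\ZZ^8$ with index a power of~$2$. Over the field $F_7$ from the proof of Theorem~\ref{thm:primary}, multiplication by a power of $2$ on $T$ therefore factors through a quasi-trivial torus. So $H^1(F_7,T)=0$, and $\xi_7=0$. Every group $H$ of type $E_8$ thus has three canonical companions $H_2$, $H_3$ and $H_5$ over the base field.

The invertible operations are also of interest, in connection with the genus problem of Chernousov--Rapinchuk--Rapinchuk~\cite{CRR}.

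\begin{corollary}\label{cor:E8}
Let $H$ be a group of type $E_8$ over a field of characteristic~$0$, and suppose that the $5$-primary part of its Rost invariant is nonzero. Then $H^{(13)}$ is not isomorphic to $H$. Yet, over every field extension, the two groups have the same maximal tori up to isomorphism and the same Tits index.
\end{corollary}

\begin{proof}
Since $13$ is prime to $n_G$, the map $\psi^{13}$ has an inverse of the form $\psi^M$. The second assertion thus follows from Theorem~\ref{thm:props}(a),(c). By Theorem~\ref{thm:rost}, the Rost invariants of the two groups differ by $168\,r(H)$. This is nonzero because $168$ is prime to~$5$.
\end{proof}

Such groups exist, since the Rost invariant of $E_8$ has order $60$; see~\cite{GMS}.

\section{Witt groups}
\label{sec:witt}

In this section $F$ has characteristic different from~$2$, and $K/F$ is a quadratic field extension. Let $(C,\gamma)$ and $(D,\delta)$ be central simple $K$-algebras with unitary $K/F$-involutions. Assume that $C$ has index a power of $2$ and that $D$ has odd degree $d$, and put
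\[
 (A,\sigma)=(C,\gamma)\otimes_K(D,\delta).
\]
Every central simple $K$-algebra with a unitary $K/F$-involution is Brauer equivalent to such a product, because the primary parts of its Brauer class have trivial corestriction \cite[(3.1)]{KMRT}. Hermitian modules are assumed to be nonsingular. The reduced dimension of an $A$-module $V$ is $\dim_KV/\deg A$.

\subsection{Normalised Morita equivalence}

Let $R$ be a finite product of field extensions of $F$. We write $A_R=A\otimes_FR$, and similarly for $C$, $D$ and $K$. We say that $R$ \emph{splits} $D$ if $D_R\simeq\End_{K_R}(Q)$ for a free $K_R$-module $Q$ of rank $d$.

In that case $\delta$ is adjoint to a hermitian form $g$ on $Q$, which is unique up to a factor in $R^\times$. Since $d$ is odd, scaling $g$ by $\lambda$ multiplies its determinant by $\lambda$ modulo norms from $K_R$. We may therefore normalise $g$ so that its determinant is a norm. This determines $g$ up to a factor that is a norm, hence it determines $(Q,g)$ up to an isometry of $D_R$-modules.

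Tensoring with $(Q,g)$ over $D_R$ is a hermitian Morita equivalence $\mu_R$ from hermitian $A_R$-modules to hermitian $C_R$-modules, and it preserves reduced dimension. By the uniqueness just noted, it commutes on isometry classes with base change along any $F$-algebra map $R\to R'$. By the projection formula, it then also commutes with transfers from a finite \'etale $R$-algebra $R'$ to~$R$.

\subsection{The $2$-primary component of a hermitian form}

Descent of Witt classes along extensions of odd degree is well understood; see~\cite{B} and the references there. The point of the next theorem is that the form itself descends, along splitting fields of $D$ that need not be Galois.

\begin{theorem}\label{thm:witt}
Let $h$ be a hermitian module over $(A,\sigma)$. There is a hermitian module $h^\flat$ over $(C,\gamma)$, unique up to isometry, such that
\begin{equation}\label{eq:flat}
 (h^\flat)_{F'}\simeq\mu_{F'}(h_{F'})\qquad\text{for every field extension $F'/F$ that splits $D$.}
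\end{equation}
It has the same reduced dimension as $h$. The map $h\mapsto h^\flat$ is additive and injective on isometry classes, and it induces an isomorphism
\[
 W(A,\sigma)\xrightarrow{\ \sim\ }W(C,\gamma).
\]
The algebra with involution adjoint to $h^\flat$ is the $2$-primary component of the one adjoint to~$h$.
\end{theorem}

\begin{proof}
If $F$ is finite then $D$ is split, and we take $h^\flat=\mu_F(h)$. Assume that $F$ is infinite. Let $V$ be the module underlying $h$, and let $n$ be its reduced dimension, so that $\End_A(V)$ has degree $n$.

A sufficiently general symmetric element of $\End_A(V)$ generates an \'etale $F$-algebra $R$ of dimension $n$ such that $K_R$ is a maximal \'etale subalgebra. Then $V$ is an $A_R$-module that is free of rank $\deg A$ over $K_R$, so $A_R$ is split. The Brauer classes of $C$ and $D$ have coprime orders, hence $R$ splits $D$.

Since $R$ acts by symmetric elements, there is a unique hermitian form $\tilde h$ on the $A_R$-module $V$ such that $h=\Tr_{R/F}(\tilde h)$. We set
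\[
 h^\flat=\Tr_{R/F}\bigl(\mu_R(\tilde h)\bigr).
\]
If $F'$ splits $D$, the compatibility of $\mu$ with base change and transfer gives
\[
 (h^\flat)_{F'}\simeq\Tr_{R\otimes F'/F'}\bigl(\mu_{R\otimes F'}(\tilde h_{F'})\bigr)
 \simeq\mu_{F'}\bigl(\Tr_{R\otimes F'/F'}(\tilde h_{F'})\bigr)\simeq\mu_{F'}(h_{F'}).
\]
This proves~\eqref{eq:flat}, and hence the equality of reduced dimensions.

A general symmetric element of $D$ generates an \'etale $F$-algebra of odd dimension $d$ that splits $D$. One of its factors is a field $L$ of odd degree. By the theorem of Bayer-Fluckiger--Lenstra~\cite{BL}, isometry and hyperbolicity of hermitian modules can be tested over $L$. Applying~\eqref{eq:flat} with $F'=L$, we see that $h^\flat$ is unique, that $h\mapsto h^\flat$ is additive and injective, and that $h^\flat$ is hyperbolic if and only if $h$ is. We thus get an injective homomorphism of Witt groups.

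To prove that it is onto, choose a linear form $s\colon L\to F$ such that the Scharlau transfer $s_*\langle1\rangle$ is Witt equivalent to $\langle1\rangle$; see \cite[Ch.~2, \S5]{Sch}. Given a hermitian module $h_0$ over $(C,\gamma)$, let $h_1$ be the hermitian $A_L$-module with $\mu_L(h_1)\simeq(h_0)_L$, and put $h=s_*(h_1)$. The equivalence $\mu_{L\otimes L}$ is obtained from $\mu_L$ by base change through either factor. Therefore
\[
 (h^\flat)_L\simeq\mu_L\bigl((s\otimes1)_*(h_1\otimes L)\bigr)
 \simeq(s\otimes1)_*\bigl((h_0)_{L\otimes L}\bigr)
 \simeq\bigl(s_*\langle1\rangle\otimes h_0\bigr)_L.
\]
It follows that $h^\flat$ is Witt equivalent to $h_0$.

Finally, view $\End_A(V)$ with its adjoint involution as a torsor under the quasi-split projective unitary group of degree $n$ for $K/F$, and let $(A',\sigma')$ be its $2$-primary component. By Theorem~\ref{thm:primary}(d), the algebra $A'$ is Brauer equivalent to $C$. It is thus isomorphic to the endomorphism algebra of the module underlying $h^\flat$. Over the odd-degree extension $F_2$ of Theorem~\ref{thm:primary}(b), the algebras $A$ and $C$ become Brauer equivalent, so $F_2$ splits $D$. By~\eqref{eq:flat}, the involution $\sigma'$ and the involution adjoint to $h^\flat$ become isomorphic over $F_2$. Unitary involutions that become isomorphic over an extension of odd degree are isomorphic, by a theorem of Barquero-Salavert~\cite[Th.~3.2]{BS}; see also~\cite{BQ}. This completes the proof.
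\end{proof}

Algebras with an involution of the first kind already have index a power of~$2$. Theorem~\ref{thm:witt} therefore shows that, in characteristic different from~$2$, every Witt group of a central simple algebra with involution is the Witt group of an algebra of $2$-power index with the same centre.

\end{document}
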